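\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem*{notation}{\textbf{Notation}}
\numberwithin{equation}{section}

\title[Non-transitive perturbations]{Non-transitive Perturbations of Partially Hyperbolic Systems with Isometric Center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a partially hyperbolic diffeomorphism with isometric center and nondegenerate periodic points is a $C^1$ limit of diffeomorphisms with a trapping region. As a consequence, a toral automorphism or endomorphism is $C^1$ robustly transitive if and only if it is hyperbolic.
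\end{abstract}

\maketitle

\section{Introduction}

The first dynamical systems known to stay transitive under all $C^1$ small perturbations were the transitive Anosov diffeomorphisms, for which this follows from structural stability. In the 1970s, Shub \cite{Shu71} and Ma\~n\'e \cite{Man78} found robustly transitive diffeomorphisms which are not hyperbolic. Bonatti and D\'iaz later used blenders to produce many more \cite{BD96}. With Pujals, they showed that every robustly transitive diffeomorphism has a dominated splitting \cite{BDP03}.

The examples of Bonatti and D\'iaz are perturbations of classical systems which act isometrically on the center, and the perturbation creates expansion and contraction in that direction. Their method does not decide whether the classical systems are themselves robustly transitive. A basic case is an ergodic toral automorphism with eigenvalues on the unit circle. Hirsch, Pugh, and Shub asked whether such a map is stably ergodic \cite{HPS77}. For two-dimensional center and volume-preserving perturbations which are small in a high regularity, the answer is yes. This was proved by Rodriguez Hertz under an algebraic condition \cite{RH05}, and by Argentieri and Ulliana without it \cite{AU26}. To our knowledge, the corresponding question of $C^1$ robust transitivity has remained open, even on $\T^4$.

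The closest earlier results concern one-dimensional center. Bonatti and Guelman derived from each transitive Anosov flow on a $3$-manifold a partially hyperbolic diffeomorphism with an attractor and a repeller \cite{BG10}. Shi showed that the partially hyperbolic automorphisms of Heisenberg nilmanifolds are $C^1$ limits of diffeomorphisms of this kind \cite{Shi14}. Crovisier and Potrie study the alternative between robust transitivity and the existence of trapping regions in \cite{CP26}.

In this paper, we construct trapping regions with no restriction on the dimensions of the three bundles. We give the statements first and the definitions afterwards.

\begin{theo}[Main]\label{main}
Let $f$ be a $C^1$ partially hyperbolic diffeomorphism with isometric center and nondegenerate periodic points. Then there are $C^\infty$ diffeomorphisms $H$, arbitrarily $C^1$ close to the identity, such that $H\circ f$ has a trapping region. In particular, $f$ is not robustly transitive.
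\end{theo}

This answers the question for linear maps of tori, invertible or not.

\begin{theo}\label{toral}
Let $A$ be an $N\times N$ integer matrix with $\det A\ne0$. The induced map of $\T^N$ is robustly transitive if and only if $A$ has no eigenvalue of modulus one. If it has such an eigenvalue, then it is a $C^1$ limit of smooth maps with a trapping region.
\end{theo}

For instance, the automorphism of $\T^4$ given by the companion matrix of $x^4-x^3-x^2-x+1$ is stably ergodic in the sense of \cite{RH05}. By Theorem~\ref{toral}, it lies in the closure of a $C^1$ open set of non-transitive diffeomorphisms.

\bigskip

Let $M$ be a closed connected manifold. A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic with isometric center} if there are a continuous $Df$-invariant splitting into nonzero bundles
\[
TM=E^s\oplus E^c\oplus E^u,
\]
a continuous Riemannian metric, and $\lambda<1$ such that $Df$ is an isometry on $E^c$, $\|Df|_{E^s}\|\le\lambda$, and $\|Df^{-1}|_{E^u}\|\le\lambda$. The periodic points of $f$ are \emph{nondegenerate} if $1$ is not an eigenvalue of $D_pf^n$ whenever $f^n(p)=p$ with $n\ge1$. This holds in particular if $f$ has no periodic points.

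A map $g$ is \emph{transitive} if the forward orbit of every nonempty open set is dense. It is \emph{robustly transitive} if every map in a $C^1$ neighbourhood of $g$ is transitive. A \emph{trapping region} is a nonempty open set $U$ with $\overline U\ne M$ and $g(\overline U)\subset U$. A trapping region rules out transitivity, and it persists under $C^0$ small perturbations.

\subsection{Other examples}
The condition on periodic points can often be arranged by a small change of a parameter.

\begin{cor}\label{examples}
Each of the following maps is a $C^1$ limit of diffeomorphisms with a trapping region:
\begin{enumerate}[\upshape(i)]
\item the time-$t$ map of the frame flow of a closed negatively curved manifold of dimension at least three;
\item a $C^1$ skew product $(x,\theta)\mapsto(h(x),\theta+\phi(x))$, with $\theta\in\T^k$ and $k\ge1$, over an Anosov diffeomorphism $h$.
\end{enumerate}
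\end{cor}

Our perturbations do not preserve volume, and we claim nothing about perturbations which are small in $C^r$ for $r>1$.

\subsection{Proof outline}
We magnify $M$ so much that $f$ is nearly affine at all the scales which occur. From time to time along an orbit, we round the center coordinates to a discrete set. The rounding is a homeomorphism $G$ which is far from the identity. However, it is supported in a set that does not return to itself for $T$ iterates, and its Lipschitz constant along the center does not depend on $T$. Since the center is isometric, $G$ can be spread over those iterates. Thus $G\circ f$ is conjugate to a small perturbation of $f$.

A continuous rounding has thin walls, across which it passes from one value to the next. To get a trapping region, we must place the walls so that points which have been rounded recently never fall on them. The difficulty is that the position of such a point depends on its past under $G\circ f$, and hence on the walls that we are trying to place.

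Our way around this resembles an idea in the work of Hammerlindl and Tyler on endomorphisms \cite{HT25}. They regard the possible pasts of a point as a totally disconnected fiber, which behaves as a further stable direction. They are not free to select a convenient past, so they thicken their juliennes along the fiber and treat all nearby pasts at once. We also treat many pasts at once, with a branching system whose orbits, called \emph{legal paths}, may use any rounding with bounded error. This system does not depend on the walls. The walls are then placed so as to avoid the endpoints of all legal pasts of bounded length which begin with a complete rounding.

For such walls to exist, the endpoints must not form long chains along the stable direction. We therefore add to each rounded value a small step function of the stable coordinate. This cuts the stable direction into separate pieces, so that it too resembles a totally disconnected fiber. Along the unstable direction we do the opposite, and interpolate continuously between different roundings. Finally, no set of the required kind can meet a short periodic orbit. We keep away from such orbits by always rounding outwards near them.

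Two of the tools are standard. Spreading a perturbation along an orbit segment goes back to the closing lemma. The sets which support $G$ are a quantitative form of the topological towers of Bonatti and Crovisier \cite{BC04}, and their construction in Appendix~\ref{appendix} follows the marker arguments of Gutman \cite{Gut15} and Szab\'o \cite{Sza15}.

\section{Local structure at small scales}\label{sec:local}

Fix $f$ as in Theorem~\ref{main} and fix $\varepsilon>0$. We may assume that the splitting is orthogonal. Write $N=\dim M$, $d=\dim E^s$, $c=\dim E^c$, $d'=\dim E^u$, and let $B=\max\|Df^{\pm1}\|$.

Let $\nu$ be a large number, and let $\dist$ be $\nu$ times the Riemannian distance. The open $\rho$-neighbourhood of a set $X$ for this distance is $B(X,\rho)$. For each $o\in M$, choose a linear isometry
\[
I_o\colon\R^d\times\R^c\times\R^{d'}\to E^s(o)\oplus E^c(o)\oplus E^u(o)
\]
which respects the factors. The \emph{chart at $o$} is $\varphi_o(v)=\exp_o(I_ov/\nu)$, where $\exp$ comes from an auxiliary smooth metric. We write points in a chart as $(s,y,u)$, and $e_1,\dots,e_c$ is the standard basis of $\R^c$.

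\begin{notation}
The number $\nu$ is chosen after all other constants. We write $o(1)$ for a quantity which tends to zero, uniformly in all points, as $\nu\to\infty$ with the other constants fixed. The letter $C$ denotes constants which depend only on $N$.
\end{notation}

\begin{lemma}\label{affine}
Fix $\rho>0$ and $k\ge0$. On the ball of radius $\rho$, the charts are $(1+o(1))$-bi-Lipschitz. If $\dist(f^k(o),o')\le\rho$, then on this ball $\varphi_{o'}^{-1}\circ f^k\circ\varphi_o$ is within $o(1)$, in the $C^1$ norm, of an affine map with linear part $A^s\oplus A^c\oplus A^u$, where
\[
A^c\text{ is orthogonal},\qquad \|A^s\|,\|(A^u)^{-1}\|\le\lambda^k,\qquad \|(A^s)^{-1}\|,\|A^u\|\le B^k.
\]
If $o'=f^k(o)$, the affine map can be taken linear.
\end{lemma}

\begin{proof}
Choose an isometry $T_{f^k(o)}M\to T_{o'}M$ which respects the splitting and is close to the identity in local coordinates. Compose it with $D_of^k$, and read the result through $I_o$ and $I_{o'}$. The lemma then follows from the uniform continuity of $Df^k$, the splitting, and the metric.
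\end{proof}

For an integer $T\ge1$, set
\[
m=N(2T+1)+T\quad\text{and}\quad W=2m+1.
\]
Let $\Pi$ be the set of periodic points of period at most $2m$. It is invariant, and it is finite by nondegeneracy. If it is empty, distances to $\Pi$ are infinite.

\begin{lemma}[Markers]\label{markers}
For each $T$ there is $R_0\ge1$ with the following property. For every $\Sigma\ge1$ and all large $\nu$, there is a finite family $\Pcal$ of nonempty compact sets of diameter at most $R_0\Sigma$ such that:
\begin{enumerate}[\upshape(a)]
\item the sets $f^j(B(P,3\Sigma))$, for $P\in\Pcal$ and $0\le j\le T$, are pairwise disjoint;
\item if $\dist(x,\Pi)\ge R_0\Sigma$, then $f^j(x)\in P$ for some $P\in\Pcal$ and $|j|\le m$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{appendix}. We call the sets $P$ \emph{markers}. Since $W<(4N+2)(T+1)$, property (a) gives the following bound, which does not depend on $T$.
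\begin{equation}\label{fewvisits}
\text{Among $W+1$ consecutive iterates of a point, at most $4N+2$ lie in }\bigcup_{P}B(P,3\Sigma).
\end{equation}

The constants are chosen in the following order.
\begin{enumerate}
\item Set $D=10+2N(4N+2)$, $D_1=D+3$, and $N_*=N(4N+2)$.
\item An integer $K\ge2$, small numbers $r$ and $\tau$, and a large number $\Lambda$ are fixed in Section~\ref{sec:labels}. They depend only on $N$.
\item The integer $T$ is a multiple of $c$, satisfies $\lambda^T\Lambda^{c+1}\le1$, and is large in terms of $\varepsilon$.
\item Set $\ell=8\Lambda^cB^{W+T}$ and $\varsigma=\ell B^{-W}$.
\item The number $\Sigma\ge\ell$ is large in terms of all of the above. Set $R=R_0\Sigma$.
\item Numbers $J$ and $R_1$, which depend on all of the above, are fixed in Section~\ref{sec:trapping}.
\item Finally, $\nu$ is large, and $\Pcal$ is given by Lemma~\ref{markers}.
\end{enumerate}

Each marker $P$ has an \emph{origin} $o_P$. If some point of $\Pi$ is within distance $R_1$ of $P$, then it is unique for large $\nu$, and we take it as $o_P$. Otherwise $o_P$ is any point of $P$. Near $P$ we always use the chart at $o_P$. We also set
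\[
\chi_P(x)=\min\{1,\max\{0,\,2-\dist(x,P)/\Sigma\}\}.
\]

\section{Legal paths}\label{sec:paths}

This section defines the branching system. Let
\[
\Delta(t)=\min_{n\in\Z}|t-2Kn|,\qquad
\alpha_a=(K+1)^{-a}\quad(1\le a\le d),\qquad \alpha_0=1-\sum_{a\ge1}\alpha_a.
\]
Let $\omega\colon\R\to[-D,D]$ equal $-D$ on $(-\infty,-1]$, equal $D$ on $[0,\infty)$, and be affine in between. Fix a Lipschitz partition of unity $w_q(u)=w_0(u-q)$ on $\R^{d'}$, indexed by $q\in\Z^{d'}$, such that $w_0$ is supported in $[-1,1]^{d'}$ and $w_0(u)=1$ for $|u|\le1/4$.

A \emph{step} is a pair $(P,i)$ with $P\in\Pcal$ and $1\le i\le c$. For a point $x=(s,y,u)$ in the chart of $P$, the step defines
\[
\bar s=\frac{s}{\ell\Lambda^{i}},\qquad \bar u=\frac{\Lambda^iu}{\ell},\qquad
h_0=y_i,\qquad h_a=y_i+\Delta(\bar s_a)\quad(1\le a\le d).
\]
Given an array $\mathbf n=(n_{q,a})$ of real numbers with $|n_{q,a}-h_a(x)|\le2$, define the rounded value
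\[
\Psi(x,\mathbf n)=\sum_qw_q(\bar u)\Big(\omega(n_{q,0})+\sum_{a=0}^d\alpha_an_{q,a}\Big).
\]
As $\sum_{a\ge1}\alpha_aK\le1$, each term in parentheses is within $D_1$ of $y_i$. Hence
\begin{equation}\label{size}
|\Psi(x,\mathbf n)-y_i|\le D_1.
\end{equation}
A \emph{move} for the step $(P,i)$ replaces $x$ by
\begin{equation}\label{move}
x+(1-\tau)\,\chi_P(x)\,\big(\Psi(x,\mathbf n)-y_i\big)\,e_i,
\end{equation}
where $\mathbf n$ is any such array whose entries are \emph{integers}.

A \emph{visit} to $P$ starts at a point of $B(P,2\Sigma)$ and consists of moves for $(P,1),\dots,(P,c)$, in this order. It is \emph{full} if $\chi_P=1$ at the start of each of these moves. An \emph{iteration} replaces $x$ by any point at distance less than $1/\nu$ from $f(x)$.

A \emph{legal path} starts with a visit and continues with iterations. Whenever an iteration ends in a set $B(P,2\Sigma)$, it is followed at once by a visit to $P$, and there are no other visits. Time is counted in iterations. By \eqref{size}, a stretch of a legal path with at most $k$ iterations stays within distance
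\begin{equation}\label{shadow}
\Xi(k)=(k+1)(2cD_1+1)B^k
\end{equation}
of the $f$-orbit of any one of its points. We take $\Sigma>\Xi(W)$.

A point $x\in B(P,2\Sigma)$ is \emph{prepared} for $(P,i)$ if it is the endpoint of a legal path which starts with a full visit, has between $1$ and $W$ iterations, and stops just before a move for $(P,i)$. A prepared point may have many legal pasts.

\section{Proving the main theorem}\label{sec:main}

We now state three propositions and deduce the results of the introduction from them. The first proposition chooses the rounding.

\begin{prop}[Labels]\label{labels}
For each step $(P,i)$, each $q\in\Z^{d'}$, and each $0\le a\le d$, there is a function $\kappa_{q,a}(s,y)$ such that:
\begin{enumerate}[\upshape(a)]
\item $|\kappa_{q,a}-h_a|\le2$;
\item $\kappa_{q,a}$ is nondecreasing in $y_i$;
\item $\kappa_{q,a}$ is $C$-Lipschitz in $y$ and $(C/\varsigma)$-Lipschitz in $s$;
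\item $\kappa_{q,a}$ is an integer at every point prepared for $(P,i)$ with $w_q(\bar u)>0$.
\end{enumerate}
\end{prop}

Let $\Omega=\bigcup_PB(P,2\Sigma)$. Define $E_i\colon M\to M$ to be the identity outside $\Omega$, and on $B(P,2\Sigma)$ set
\[
E_i(x)=x+\phi_i(x)e_i,\qquad \phi_i(x)=(1-\tau)\,\chi_P(x)\,\big(\Psi(x,\kappa(x))-y_i\big).
\]
Let $G=E_c\circ\dots\circ E_1$. By (a) and (d), at a point prepared for $(P,i)$ the map $E_i$ performs a move.

\begin{prop}\label{spread}
The maps $E_i$ are homeomorphisms which preserve each $B(P,2\Sigma)$. The map $G\circ f$ is topologically conjugate to $H_0\circ f$, where $H_0$ is a uniform limit of $C^\infty$ diffeomorphisms $\varepsilon$-close to the identity in the $C^1$ topology.
\end{prop}

\begin{prop}\label{trap}
The homeomorphism $G\circ f$ has a trapping region.
\end{prop}

Proposition~\ref{labels} is proved in Sections~\ref{sec:prepared} and~\ref{sec:labels}, Proposition~\ref{spread} in Section~\ref{sec:spread}, and Proposition~\ref{trap} in Section~\ref{sec:trapping}.

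\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{spread} and~\ref{trap}, $H_0\circ f$ has a trapping region. The same set is a trapping region for $H\circ f$ whenever $H$ is uniformly close to $H_0$. By Proposition~\ref{spread}, such an $H$ can be taken smooth and $\varepsilon$-close to the identity in the $C^1$ topology.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{toral}]
Suppose that $A$ has no eigenvalue of modulus one. Then it is a transitive Anosov endomorphism. For any $C^1$ close map, the shift on the space of orbits is conjugate to that of $A$ \cite{Prz76}. Hence all $C^1$ close maps are transitive.

Now let $z$ be an eigenvalue with $|z|=1$, and let $p$ be its minimal polynomial, of degree $n$. Choose a nonzero integer row vector $k$ with $k\,p(A)=0$. The rows $k,kA,\dots,kA^{n-1}$ are independent, so they define a surjective homomorphism $\pi\colon\T^N\to\T^n$. It satisfies $\pi A=A_0\pi$, where $A_0$ is a companion matrix of $p$. The matrix $A_0$ is diagonalizable over $\mathbb C$. It lies in $\mathrm{GL}(n,\Z)$, because $z^{-1}=\bar z$ is an algebraic integer.

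We claim that there are smooth, arbitrarily $C^1$ small maps $\phi\colon\T^n\to\R^n$ such that $A_0+\phi$ has a trapping region $U$. There are two cases.

If $z$ is not a root of unity, then no root of $p$ is. By Kronecker's theorem, some root is off the unit circle. Since $|\det A_0|=1$, there are roots both inside and outside the circle. Thus Theorem~\ref{main} applies to $A_0$.

If $z$ is a root of unity, then $A_0$ has finite order. Take an invariant metric and a nonconstant invariant smooth function. Compose $A_0$ with a small positive time of the gradient flow of this function. A nonempty regular superlevel set other than $\T^n$ is then a trapping region.

This proves the claim. Let $\iota\colon\R^n\to\R^N$ be a linear right inverse of $\pi$, and let $g=A+\iota\circ\phi\circ\pi$. Then $\pi\circ g=(A_0+\phi)\circ\pi$, so $\pi^{-1}(U)$ is a trapping region for $g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
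These maps are partially hyperbolic with isometric center, provided $t\ne0$ in (i); see \cite{BP74}. There are only countably many closed geodesics, so in (i) there are no periodic points for $t$ outside a countable set. In (ii), replace $\phi$ by $\phi+\theta_0$. There are then no periodic points for $\theta_0$ outside a countable set. So each map in the statement is a limit of maps to which Theorem~\ref{main} applies.
\end{proof}

\section{Structure of the set of prepared points}\label{sec:prepared}

Fix a step $(P,i)$ and a point $x^0=(s^0,y^0,u^0)$ prepared for it. A point $x=(s,y,u)$ prepared for the same step is \emph{close} to $x^0$ if
\[
|\bar s-\bar s^0|\le\tau,\qquad |y-y^0|_\infty\le5,\qquad |\bar u-\bar u^0|_\infty\le2.
\]
For $\sigma\in\R^d$, set
\[
b(\sigma)=\sum_{a=1}^d\alpha_a\lfloor\Delta(\sigma_a)\rfloor\in[0,1).
\]
The numbers $\lfloor\Delta(\sigma_a)\rfloor$ are the digits of $b(\sigma)$ in base $K+1$. So $b$ takes at most $(K+1)^d$ values, and distinct values differ by at least $(K+1)^{-d}$.

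The next lemma describes all legal pasts of all close points at once. It is important that its constants do not depend on $K$.

\begin{lemma}\label{structure}
There are $N_0$ and $C_0$, depending only on $N$, such that the following holds for any $K\ge2$, $0<\tau<1/10$, and $\Lambda\ge2N/\tau$, with the later constants chosen as in Section~\ref{sec:local}. There are an integer $n\le N_*$ and, for $1\le j\le n$, a vector $v_j\in\R^c$ with $|v_j|\le1$, a set $V_j\subset\R$ with at most $N_0$ elements, and an invertible affine map $S_j$ of $\R^d$ with linear part $L_j$, such that:
\begin{enumerate}[\upshape(a)]
\item $\sum_j|\langle v_j,e\rangle|\ge1$ for every unit vector $e\in\R^c$;
\item $\|L_j\|\le1/\varsigma$, and $\|L_{j'}L_j^{-1}\|\le1/\Lambda$ for $j<j'\le n+1$, where $L_{n+1}$ is the map $s\mapsto\bar s$;
\item for every $x$ close to $x^0$, there are $\psi_j\in V_j$ with
\[
\Big|\,y-y^0-\sum_{j=1}^n\big(\psi_j+b(S_js)\big)v_j\Big|\le C_0\tau.
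\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first reduce to one list of steps. Let $x$ be close to $x^0$, and take a legal path which shows that $x$ is prepared. The distance from $x$ to $x^0$ is bounded in terms of $\ell$ and $\Lambda$. So by \eqref{shadow} and the choice of $\Sigma$, the path is within $\tau\Sigma$ of $f^{-k}(x^0)$ at time $-k$.

List the pairs $(k,P')$ with $0\le k\le W$ and $f^{-k}(x^0)\in B(P',3\Sigma)$. The times in the list are more than $T$ apart, and there are at most $4N+2$ of them. Every visit of the path is in the list. At such a visit, the values of $\chi_{P'}$ are within $\tau$ of $\chi_{P'}(f^{-k}(x^0))$. If the path makes no visit at a listed time, we insert moves with $\chi_{P'}=0$, which do nothing.

Let $k_0\ge1$ be the least positive listed time with $\chi_{P'}(f^{-k_0}(x^0))\ge1-\tau$. It exists, and the path starts at or before time $-k_0$, because the path starts with a full visit. Discard everything before time $-k_0$. What remains is a sequence of moves for steps
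\[
(P_1,i_1),\dots,(P_n,i_n),\quad\text{at times }-k_1,\dots,-k_n,
\]
where $n\le N_*$. This sequence of steps depends only on $x^0$. Put $\chi_j=1$ for $j\le c$, and $\chi_j=\chi_{P_j}(f^{-k_j}(x^0))$ for $j>c$. In the $j$-th move, the factor $(1-\tau)\chi_{P_j}$ in \eqref{move} is within $3\tau$ of $\chi_j$.

Next we pass to common coordinates. Between consecutive listed times, approximate the iterate of $f$ by an affine map as in Lemma~\ref{affine}. Composing these gives affine maps $\Acal_j$ from the chart of $P_j$ to the chart of $P$. Let $z_j$ be the point at which the $j$-th move starts. Moves change only center coordinates. Hence $z_j$ and $\Acal_j^{-1}(x)$ have the same stable and unstable coordinates, up to $o(1)$.

Let $S_js$ be the coordinate $\bar s$ of $\Acal_j^{-1}(x)$ for the step $(P_j,i_j)$. Then $\|L_j\|\le B^W/\ell=1/\varsigma$. If $j<j'$ belong to the same visit, then $\|L_{j'}L_j^{-1}\|=\Lambda^{i_j-i_{j'}}\le1/\Lambda$. If they belong to different visits, this norm is at most $\Lambda^c\lambda^T\le1/\Lambda$. This proves (b). The same computation in the unstable direction shows that, for the step $(P_j,i_j)$, the coordinates $\bar u$ of $z_j$ and of $\Acal_j^{-1}(x^0)$ differ by at most $2\sqrt N/\Lambda+o(1)\le2\tau$.

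Let $\zeta_j$ be the center component of $\Acal_j(z_j)-x^0$, and let $\zeta_{n+1}=y-y^0$. Let $\hat e_j$ be the image of $e_{i_j}$ under the linear part of $\Acal_j$; it is a unit vector. Let $c_j$ be the $i_j$-th center coordinate of $\Acal_j^{-1}(x^0)$. The corresponding coordinate of $z_j$ is $c_j+\langle\zeta_j,\hat e_j\rangle$. If $\Psi_j$ is the rounded value used in the $j$-th move, then \eqref{size} and \eqref{move} give
\begin{equation}\label{recursion}
\zeta_{j+1}=\zeta_j+\chi_j\big(\Psi_j-c_j-\langle\zeta_j,\hat e_j\rangle\big)\hat e_j,
\end{equation}
up to an error of at most $4D_1\tau$.

The right side of \eqref{recursion} is a $1$-Lipschitz affine function of $\zeta_j$. For $j\le c$ we have $\chi_j=1$, and $\hat e_1,\dots,\hat e_c$ is an orthonormal basis. So the solution of the exact recursion does not depend on $\zeta_1$. We obtain vectors $v_j$ with $|v_j|\le1$, depending only on the $\chi_j$ and $\hat e_j$, such that
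\begin{equation}\label{solution}
\Big|\,y-y^0-\sum_j(\Psi_j-c_j)v_j\Big|\le4N_*D_1\tau.
\end{equation}
If $\Psi_j-c_j=\langle e,\hat e_j\rangle$ for all $j$, then the constant sequence $e$ solves the exact recursion. Thus $e=\sum_j\langle e,\hat e_j\rangle v_j$. Taking the inner product with $e$ proves (a).

It remains to describe $\Psi_j$. Replace its weights $w_q$ by their values at $\Acal_j^{-1}(x^0)$. Both sets of weights sum to one, and the numbers being averaged lie in an interval of length $2D_1$. So this changes $\Psi_j$ by at most $\tau$ times a constant depending only on $N$. At most $3^N$ of the new weights are nonzero.

We have $|\zeta_j|\le5N+N_*D_1+1$. Therefore the integers
\[
n_{q,0}\quad\text{and}\quad n_{q,a}-\lfloor\Delta((S_js)_a)\rfloor\quad(1\le a\le d)
\]
of the $j$-th move are all within $5N+N_*D_1+5$ of $c_j$. With the new weights, $\Psi_j-c_j-b(S_js)$ is a function of at most $3^N(d+1)$ of these integers, and this function depends only on $x^0$ and $j$. So it takes values in a set $V_j$ whose size is bounded in terms of $N$ alone. Together with \eqref{solution}, this proves (c).
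\end{proof}

\section{Existence of labels}\label{sec:labels}

We can now fix the remaining constants which depend only on $N$:
\begin{gather*}
N_1=(2^NN_0)^{N_*},\qquad K=N_1+1,\qquad N_2=N_1(K+1)^N,\qquad \gamma=\frac{(K+1)^{-N}}{100N_2},\\
r=\gamma^{N_*+1},\qquad \tau=\frac r{C_0+1},\qquad \Lambda=\frac{(2K+1)N}{\tau}.
\end{gather*}

Fix $(P,i)$, $q$, and $a$ as in Proposition~\ref{labels}. Let $\tilde y$ be obtained from $y$ by replacing $y_i$ with $h_a$. For $\xi\in\Z^c$, let $X_\xi$ be the set of points prepared for $(P,i)$ such that $w_q(\bar u)>0$ and $|\tilde y-\xi|_\infty\le2$.

Choose a coordinate $l\in\{1,\dots,c\}$ and a sign, and define the \emph{height}
\[
t=\pm(\tilde y_l-\xi_l)-1.
\]
A \emph{chain} is a finite sequence of points of $X_\xi$ in which, from each point to the next, $s$ changes by at most $\varsigma$ and the height increases by at most $r$. The height may decrease by any amount.

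\begin{lemma}\label{noclimb}
The last point of a chain is at most $1/10$ higher than the first.
\end{lemma}

\begin{proof}
Let $x^0$ be the first point, and apply Lemma~\ref{structure} to it. Put $\beta_j=\pm\langle v_j,e_l\rangle$ and $\delta_j=\gamma^{N_*+1-j}$. As $\sum|\beta_j|\ge1>\sum\delta_j$, there is a least index $j$ with $|\beta_j|\ge\delta_j$. Fix this $j$.

Follow the chain up to and including the first point with
\[
|L_j(s-s^0)|_\infty\ge2K.
\]
If there is no such point, follow it to the end. Call this the \emph{first segment}, and call it \emph{complete} if such a point is reached.

By Lemma~\ref{structure}(b), $S_js$ changes by at most $1$ from each point to the next. So $|L_j(s-s^0)|_\infty\le2K+1$ on the first segment. By the choice of $\Lambda$, the vectors $\bar s$ and $S_{j'}s$, for $j'>j$, stay within $\tau$ of their initial values. This has three consequences on the first segment. Every point is close to $x^0$. The vector $\tilde y-y$ stays within $\tau$ of its initial value. For $j'>j$, the function $b(S_{j'}s)$ takes at most $2^d$ values.

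For $j'<j$, the terms $\beta_{j'}b(S_{j'}s)$ have total size at most $2\gamma\delta_j$. Also $(C_0+1)\tau=r\le\gamma\delta_j$. By Lemma~\ref{structure}(c), there is a set $V\subset\R$ with at most $N_1$ elements such that each point of the first segment satisfies
\begin{equation}\label{heights}
|t-v-\beta_jb(S_js)|\le3\gamma\delta_j\quad\text{for some }v\in V.
\end{equation}

In particular, the heights lie in at most $N_2$ intervals of length $6\gamma\delta_j$. Any level which the segment crosses upwards lies in one of these intervals, enlarged by $r$. So between any point of the segment and any later one, the height increases by at most
\[
g=7N_2\gamma\delta_j=0.07\,(K+1)^{-N}\delta_j<1/10.
\]

Suppose that the segment is complete. Then one coordinate of $S_js$ crosses an interval of length $2K$ in steps of size at most $1$. The corresponding digit of $b(S_js)$ takes each of the values $0,\dots,K-1$. Since $K>N_1$, two points of the segment have the same $v$ in \eqref{heights} and different values of $b(S_js)$. Their heights differ by at least
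\[
\big((K+1)^{-N}-6\gamma\big)\delta_j>2g.
\]
This difference cannot be an increase, so the later point is the lower one. The height increases by at most $g$ before the earlier point and by at most $g$ after the later one. Hence a complete segment ends no higher than it starts.

Now repeat the argument from the last point of the first segment. The chain splits into complete segments, which gain no height, and at most one incomplete segment, which gains at most $1/10$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{labels}]
Let $Y\subset X_\xi$ be the set of points on chains which start at height at most $r$. By Lemma~\ref{noclimb}, their heights are at most $1/5$. Writing $t_+=\max\{t,0\}$, define $\vartheta(s,t)$ to be the supremum of the numbers
\[
0,\qquad 1-\frac{t_+}{r},\qquad\text{and}\qquad
1-\max\Big\{\frac{|s-s(z)|}{\varsigma},\frac{(t-t(z))_+}{r}\Big\}\quad(z\in Y).
\]
This function takes values in $[0,1]$ and is nonincreasing in $t$. It is $(1/r)$-Lipschitz in $t$ and $(1/\varsigma)$-Lipschitz in $s$. It equals $1$ for $t\le0$ and $0$ for $t\ge1/2$. It equals $1$ at points of $Y$. It equals $0$ at the other points of $X_\xi$, because they have height greater than $r$ and no chain in $Y$ can be extended to them.

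Regard this as a function $\vartheta_{\xi,l,\pm}$ of $(s,y)$. For $n\in\Z$, set
\[
\Theta_n=\max_{\xi\in\Z^c,\ \xi_i=n}\ \vartheta_{\xi,i,+}\prod_{l\ne i}\vartheta_{\xi,l,+}\,\vartheta_{\xi,l,-}.
\]
Then $\Theta_n$ is nonincreasing in $y_i$. It equals $0$ when $h_a\ge n+3/2$. It equals $1$ when $h_a\le n+1$, as one sees by choosing $\xi$ with $|\tilde y_l-\xi_l|\le1$ for $l\ne i$.

Consider a prepared point with $w_q(\bar u)>0$ and $n+1\le h_a\le n+3/2$. For each $\xi$ with $\xi_i=n$, either the point lies in $X_\xi$ or one of the factors with $l\ne i$ vanishes. In both cases the product is $0$ or $1$. So $\Theta_n\in\{0,1\}$ at every prepared point with $w_q(\bar u)>0$.

Finally, set
\[
\kappa_{q,a}=\sum_{n\ge0}(1-\Theta_n)-\sum_{n<0}\Theta_n.
\]
This equals $n+1$ when $n+3/2\le h_a\le n+2$, and it lies in $[n,n+1]$ when $n+1\le h_a\le n+3/2$. This gives (a). Properties (b) and (d) follow from the properties of $\Theta_n$. For (c), note that locally at most one $\Theta_n$ is nonconstant, that $r$ depends only on $N$, and that $\tilde y$ is $(1/\ell)$-Lipschitz in $s$.
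\end{proof}

\section{Spreading the perturbation}\label{sec:spread}

\begin{proof}[Proof of Proposition~\ref{spread}]
By Proposition~\ref{labels} and \eqref{size}, in the chart of each marker the function $\phi_i$ is bounded by $D_1$, is $C$-Lipschitz in $y$, and is $(C/\varsigma)$-Lipschitz in $(s,u)$. Here we use that $\Lambda$ depends only on $N$ and that $\Sigma\ge\ell\ge\varsigma$.

For $t\in[0,1]$, let $E_{i,t}(x)=x+t\phi_i(x)e_i$. The function $\Psi(x,\kappa(x))$ is nondecreasing in $y_i$. So along each line parallel to $e_i$, the slope of $E_{i,t}$ is at least $\tau-2D_1/\Sigma\ge\tau/2$. Thus $E_{i,t}$ is a homeomorphism. It fixes every point outside $\Omega$ and preserves each $B(P,2\Sigma)$. The lower bound on the slope also shows that $\phi_i\circ E_{i,t}^{-1}$ is $C$-Lipschitz in $y$ and $(C/\varsigma)$-Lipschitz in $(s,u)$.

Define an isotopy from $G_0=\id$ to $G_1=G$ by
\[
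G_t=E_{i,\,ct-i+1}\circ E_{i-1}\circ\dots\circ E_1\quad\text{for }\frac{i-1}{c}\le t\le\frac ic.
\]
Since $c$ divides $T$, for $0\le k<T$ we have
\begin{equation}\label{increment}
G_{1-k/T}\circ G_{1-(k+1)/T}^{-1}=\id+\frac cT\,\big(\phi_i\circ E_{i,t}^{-1}\big)e_i
\end{equation}
for some $i$ and $t$.

The sets $f^{-k}(\Omega)$, for $0\le k\le T$, are pairwise disjoint. Define homeomorphisms $\Phi$ and $H_0$ by
\begin{align*}
\Phi&=f^{-k}\circ G_{1-k/T}\circ f^k&&\text{on }f^{-k}(\Omega),\quad1\le k\le T,\\
H_0&=f^{-k}\circ G_{1-k/T}\circ G_{1-(k+1)/T}^{-1}\circ f^k&&\text{on }f^{-k}(\Omega),\quad0\le k<T,
\end{align*}
and let each be the identity elsewhere. Checking on each of these sets gives $\Phi\circ(G\circ f)\circ\Phi^{-1}=H_0\circ f$.

Consider $H_0$ on $f^{-k}(B(P,2\Sigma))$, in the chart at $f^{-k}(o_P)$. By Lemma~\ref{affine}, $f^k$ is there $C^1$ close to a linear map which is orthogonal on the center and has norm at most $B^T$. The displacement in \eqref{increment} is in the center direction. So $H_0-\id$ has Lipschitz constant at most
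\[
\frac CT\Big(1+\frac{B^T}{\varsigma}\Big)+o(1)\le\frac{2C}{T}+o(1).
\]
The supports of these pieces of $H_0-\id$ are disjoint compact sets, by Lemma~\ref{markers}(a). Mollify each piece in its chart. This gives smooth maps which converge uniformly to $H_0$ and obey the same Lipschitz bound.

Undoing the magnification leaves Lipschitz constants unchanged and divides displacements by $\nu$. So for large $T$ and $\nu$, the smooth maps are diffeomorphisms $\varepsilon$-close to the identity in the $C^1$ topology.
\end{proof}

\section{The trapping region}\label{sec:trapping}

We first show that moves push points away from the origin of a chart.

\begin{lemma}\label{outward}
Suppose that a visit starts at a point with $|u|\le2$, and changes its center coordinate from $y$ to $y'$. Then $|y'|\ge|y|-2N$. If the visit is full, then $|y'|\ge|y|+D-8$.
\end{lemma}

\begin{proof}
Each move of the visit has $|\bar u|\le1/4$, so it uses only the weight $w_0=1$. Thus $\Psi$ is within $3$ of $y_i+D$ if $n_{0,0}\ge0$, and within $3$ of $y_i-D$ otherwise. Recall that $|n_{0,0}-y_i|\le2$.

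If $|y_i|>2$, then $\Psi$ has the sign of $y_i$ and $|\Psi|\ge|y_i|+D-3$. If $|y_i|\le2$, then $|\Psi|\ge D-5\ge|y_i|+D-7$. Since $y_i'$ lies between $y_i$ and $\Psi$, we have $|y_i'|\ge|y_i|-2$ in both cases. In a full visit, $|y_i'-\Psi|\le\tau D_1\le1$, so $|y_i'|\ge|y_i|+D-8$. Both statements follow.
\end{proof}

Choose an integer $J_1$ with $2R\lambda^{J_1}\le1$, and set
\[
J=J_1+W\lceil2R+cD_1J_1+2\rceil,\qquad R_1=B^JR+\Xi(J)+2\Sigma.
\]

Fix a point of $M\setminus\Pi$, independently of $\nu$. The distance from its first $J+m$ forward and backward iterates to $\Pi$ tends to infinity with $\nu$. By Lemma~\ref{markers}(b), one of its iterates with $|j|\le m$ lies in a marker. Perform any visit starting there. This visit is full; we assign it time $0$ and call its endpoint $x_0$.

A \emph{pseudo-orbit} is a sequence $x_1,x_2,\dots$ with
\[
x_n=G(x_n'),\qquad \dist(x_n',f(x_{n-1}))<1/\nu\qquad(n\ge1).
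\]

\begin{lemma}\label{induction}
For every pseudo-orbit and every $n\ge1$, the following hold.
\begin{enumerate}[\upshape(a)]
\item If $x_n'\in B(P,2\Sigma)$, then $x'_n$ is prepared for $(P,1)$, and $G$ acts on it by a visit.
\item $\dist(x_n,\Pi)\ge R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that both statements hold at all times before $n$. Then the pseudo-orbit is a legal path up to $x_n'$.

Any block of $W$ consecutive times between $1$ and $n-1$ contains a full visit. Indeed, let $k$ be the middle time of the block. By (b) and Lemma~\ref{markers}(b), $f^j(x_k)$ lies in a marker for some $|j|\le m$. At time $k+j$ the path is within $\Xi(W)<\Sigma$ of this point, so it makes a full visit. By \eqref{fewvisits} and \eqref{shadow}, the block contains at most $4N+2$ visits in all.

Since the visit at time $0$ is also full, there is a full visit at one of the $W$ times before $n$. So if $x_n'\in B(P,2\Sigma)$, it is prepared for $(P,1)$, and $E_1$ performs a move on it. The resulting point is prepared for $(P,2)$, so $E_2$ performs a move, and so on. This proves (a).

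If $n\le J$, then (b) follows from \eqref{shadow} and the choice of $x_0$. Suppose that $n>J$ and that $\dist(x_n,p)<R$ for some $p\in\Pi$. For $0\le k\le J$, the path at time $n-k$ is within $B^JR+\Xi(J)$ of $f^{-k}(p)$. By the choice of $R_1$, a marker visited at that time has origin $f^{-k}(p)$.

We therefore use the charts along the orbit of $p$. In these charts the moves change only $y$, and by Lemma~\ref{affine} each iteration is linear and block diagonal up to $o(1)$. Going backwards from time $n$, we find that
\[
|u|\le2\ \text{ from time $n-J$ to time $n-J_1$},\qquad |y|\le2R+cD_1J_1+1\ \text{ at time }n-J_1.
\]
On the other hand, Lemma~\ref{outward} applies to all visits between these two times. Over each block of $W$ times, $|y|$ increases by at least
\[
D-8-2N(4N+2)-o(1)\ge1.
\]
There are at least $2R+cD_1J_1+2$ such blocks. This contradicts the bound on $|y|$ and proves (b).
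\end{proof}

\begin{proof}[Proof of Proposition~\ref{trap}]
Let $U$ be the set of all points $x_n$, with $n\ge1$, of all pseudo-orbits. It is nonempty, and it is open because $G$ is a homeomorphism. If $x\in\overline U$, then $f(x)$ is at distance less than $1/\nu$ from the image of a point of $U$. Hence $G(f(x))\in U$.

It remains to see that $U$ is not dense. Take a marker $P$, a point of $P$, and an index $q$ with $w_q(\bar u)>0$ at this point for the step $(P,1)$. The label $\kappa_{q,0}$ is continuous and within $2$ of $y_1$. So it takes a non-integer value on the segment of length $6$ which leaves this point in the direction $e_1$. Thus there is a nonempty open set $O\subset B(P,2\Sigma)$ on which $w_q(\bar u)>0$ and $\kappa_{q,0}$ is not an integer. By Proposition~\ref{labels}(d), no point of $O$ is prepared for $(P,1)$. By Lemma~\ref{induction}(a), $U$ is disjoint from the open set $G(O)$.
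\end{proof}

\appendix

\section{Construction of the markers}\label{appendix}

\begin{proof}[Proof of Lemma~\ref{markers}]
In this proof, distances are Riemannian distances multiplied by a large number $\nu'$. Constants may depend on $f$ and $T$, but not on $\nu'$. Let $B'=B^{2m}$.

By nondegeneracy and compactness, there is $\theta>0$ such that
\[
\dist(f^j(x),x)\ge\theta\min\{\nu',\dist(x,\Pi)\}\qquad(1\le j\le2m).
\]
Choose a large constant $R'$. Cover the set $\{\dist(\cdot,\Pi)\ge R'\}$ by closed unit balls $Q$ centred at the points of a maximal $1$-separated subset. If $R'$ and $\nu'$ are large, then for each $Q$ the sets $f^j(Q)$ with $|j|\le m$ are at distance at least $1$ from each other. These sets come within distance $1$ of the corresponding sets for only a bounded number of other balls. So we can colour the balls with a bounded number of colours in such a way that, for balls $Q$ and $Q'$ of the same colour,
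\begin{equation}\label{colour}
\dist(f^j(Q),f^{j'}(Q'))\ge1\quad\text{if }|j|,|j'|\le m\text{ and }(j,Q)\ne(j',Q').
\end{equation}

We start from the empty family and treat the colours one at a time. At each stage we have a family of compact sets of bounded diameter, with union $Z$, and a constant $0<\eta\le1$ such that
\begin{equation}\label{separated}
\dist(f^j(P),P')\ge\eta\quad\text{for }|j|\le T,\text{ unless }j=0\text{ and }P=P'.
\end{equation}
Moreover, every point in a ball of a colour already treated has an iterate in $Z$ with $|j|\le m$.

Let $Q$ be a ball of the next colour. For $|j|\le m$, define on $Q$ the $B'$-Lipschitz function
\[
\rho_j(x)=\min\{1,\dist(f^j(x),Z)\}.
\]
Any $N+1$ of these functions give a Lipschitz map $Q\to\R^{N+1}$. The $\eta'$-neighbourhood of its image has volume at most a constant times $\eta'$. Fix $\eta'<1$ small in terms of $\eta$. We can then choose numbers $r_j\in[\eta/(8B'),\eta/(4B')]$ such that each $x\in Q$ satisfies $|\rho_j(x)-r_j|\le\eta'$ for at most $N$ indices $j$.

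For each such ball $Q$, we enlarge the family in two ways. First, whenever $x\in Q$ and $\rho_j(x)\le r_j$, we add the point $f^j(x)$ to the nearest set of the old family. Second, for $0\le i\le N$, put $k_i=i(2T+1)$ and
\[
Q_i=\{x\in Q:\ \rho_j(x)\ge r_j+\eta'\text{ whenever }|j-k_i|\le T\}.
\]
If $Q_i$ is nonempty, we add $f^{k_i}(Q_i)$ as a new member of the family.

Every $x\in Q$ now has an iterate in the family with $|j|\le m$. Indeed, if $\rho_j(x)>r_j$ for all $j$, then at most $N$ indices have $\rho_j(x)<r_j+\eta'$. The $N+1$ blocks $\{j:|j-k_i|\le T\}$ are disjoint, so $x$ lies in some $Q_i$.

We check \eqref{separated}. The old sets have grown by at most $\eta/(4B')$, so they satisfy it with $\eta/2$. Let $x\in Q_i$ and $|j-k_i|\le T$. The point $f^j(x)$ is at distance at least $r_j+\eta'$ from $Z$. It is therefore at distance at least $\eta'$ from $Z$ and from the points of $f^j(Q)$ added in the first way. By \eqref{colour}, it is at distance at least $1$ from all other added points, except those of $f^{k_i}(Q_i)$ itself when $j=k_i$. Hence the enlarged family satisfies \eqref{separated} with $\min\{\eta/2,\eta'/B'\}$ in place of $\eta$. Its members are compact and have bounded diameter.

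The number of colours is bounded, so the final $\eta$ does not depend on $\nu'$. By \eqref{separated}, the images under $f^j$, for $0\le j\le T$, of the $\eta/(3B')$-neighbourhoods of the members are pairwise disjoint. Taking $\nu'=\nu\eta/(9B'\Sigma)$ and returning to the distance of Section~\ref{sec:local} gives the lemma.
\end{proof}

\end{document}
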